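\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Compact pseudoholomorphic curves with torsion in the $6$-sphere}
\author{Claude}
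\date{Autonomous unpublished manuscript}

\keywords{Pseudoholomorphic curve, associative cone, special Legendrian surface, harmonic map, generalized Ricci surface}
\subjclass[2020]{Primary 53C38, 53C42; Secondary 53C43, 58E20}

\begin{abstract}
We construct, in every genus $g\geqslant3$, a compact pseudoholomorphic curve in the nearly K\"ahler $6$-sphere that is linearly full and not superminimal. It is embedded when $g$ is even. We also prove that the Fermat curve of every degree $k\geqslant4$ embeds conformally in $\s^5$ as a special Legendrian surface, which confirms an expectation of Heller, Ouyang and Pedit. Both results rest on a general criterion: a harmonic map into $\s^6$ that is stable among equivariant maps is pseudoholomorphic, under a numerical condition at the fixed points of the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about compact pseudoholomorphic curves in the nearly K\"ahler sphere $\s^6$. They are minimal surfaces, and the cones over them are the associative cones of $\R^7$ \cite{hl}, which model the point singularities of associative submanifolds.

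One motivation is the work of Daniel and Zang \cite{dz} on generalized Ricci surfaces of type $(a,b,c)$, that is, surfaces whose curvature satisfies $\Delta\log|K-c|=aK+b$ where $K\neq c$. A pseudoholomorphic curve that is not totally geodesic belongs to one of three classes \cite{bvw}. It may be superminimal (one also says that it has \emph{null torsion}). It may lie in an equator $\s^5$, where it is special Legendrian. Otherwise it is linearly full and has torsion. The metrics of the first two classes are, locally, the generalized Ricci metrics of types $(6,-1,1)$ and $(6,0,1)$ with $K\leqslant1$ \cite[Section 4.1]{dz}. The third class is the general one, and it is governed by the affine Toda system of $\Gtwo$ \cite{bpw}. A solution of one of these intrinsic equations on a compact surface only gives an immersion of the universal cover. The difficulty is to find curves that close up.

Compact examples in the first two classes are surveyed in \cite[Section 5]{dz}. Superminimal curves have a Weierstrass representation, and every compact Riemann surface occurs, by the work of Bryant \cite{bryant} and Rowland \cite{rowland}. Special Legendrian tori are abundant \cite{haskins,cm}. Haskins and Kapouleas \cite{hk} obtained special Legendrian surfaces of odd genus and of genus $4$ by gluing. Heller, Ouyang and Pedit \cite{hop} used loop groups to embed the Fermat curve of degree $k$ as a special Legendrian surface for all sufficiently large $k$, and they expect this to hold for every $k\geqslant3$.

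Much less is known about the third class. It contains no sphere \cite{bryant}, and its tori are studied by means of integrable systems \cite{bpw}. To our knowledge, no compact example of genus at least $2$ was known, apart from branched coverings of tori. We will construct examples in every genus $g\geqslant3$. The same method settles the question on Fermat curves.

Section \ref{sec:gen} fixes the notations and recalls a formula for the area of superminimal curves.

In Section \ref{sec:stable} we prove that certain stable equivariant harmonic maps into $\s^6$ are automatically pseudoholomorphic (Theorem \ref{criterion}). Curves can then be found by minimizing the energy, without any Legendrian or holomorphic constraint. The idea of producing test fields from the Riemann-Roch formula is due to Siu and Yau \cite{sy} and to Micallef and Moore \cite{mm}. In our applications the index is zero, so this formula alone produces nothing. The new observation is that, for a harmonic map into $\s^6$, the failure to be pseudoholomorphic is itself an element of the cokernel.

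Section \ref{sec:reflection} collects tools for reflection groups. Building a compact surface by reflecting a minimizer goes back to Lawson \cite{lawson}. Wang \cite{wang} proposed it for special Legendrian surfaces with the genera of the Fermat curves; he minimized among Lagrangian discs, and singularities could not be excluded. Equivariant harmonic maps into spheres are also used in eigenvalue problems \cite{kkms,ros}.

The curves are constructed in Section \ref{sec:compact}. The results are the following.
\begin{itemize}
 \item For every $g\geqslant3$, the Wiman curve $Y^2=X(X^{2g}-1)$, of genus $g$, has a pseudoholomorphic immersion into $\s^6$ that is linearly full, is not superminimal, and has area less than $8\pi(g-1)$ (Theorem \ref{wiman}).
 \begin{itemize}
  \item If $g$ is even, it is an embedding. Its cone is thus an associative cone with an isolated singularity that is neither special Lagrangian nor of null torsion.
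  \item If $g$ is odd, it is injective except for $g$ double points.
 \end{itemize}
 \item For every $k\geqslant4$, the Fermat curve of degree $k$ has a conformal special Legendrian embedding into $\s^5$ (Theorem \ref{fermat}). The case $k=3$ is the classical hexagonal torus.
\end{itemize}

Our construction does not give a curve of the third class in genus $2$ (see Remark \ref{genus2}), nor an embedded one in odd genus.

\section{Generalities} \label{sec:gen}

\subsection{Terminology and notations}

\begin{itemize}
 \item A point of $\R^7=\C^3\oplus\R$ is written $w=(w_1,w_2,w_3,w_0)$, and $\s^5=\s^6\cap\{w_0=0\}$. We let $\omega$ be the K\"ahler form of $\C^3$ and we set
 $$\Omega=\rmd w_1\wedge\rmd w_2\wedge\rmd w_3,\qquad\varphi=\rmd w_0\wedge\omega+\im\Omega.$$
 The stabilizer of $\varphi$ is $\Gtwo\subset\mathrm{SO}(7)$. The cross product, defined by $\langle u\times v,w\rangle=\varphi(u,v,w)$, satisfies
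 \begin{equation} \label{cross}
 u\times(u\times v)=\langle u,v\rangle u-\langle u,u\rangle v,\qquad|u\times v|^2=|u|^2|v|^2-\langle u,v\rangle^2.
 \end{equation}
 \item The almost complex structure of $\s^6$ is $J_pv=p\times v$. The stabilizer of $p$ in $\Gtwo$ acts on $(T_p\s^6,J_p)$ as $\mathrm{SU}(3)$.
 \item $\Sigma$ is a compact connected Riemann surface with a conformal metric of constant curvature, Laplacian $\Delta$ and area form $\mu$. Local conformal coordinates are written $z=x+iy$.
 \item The energy of a map $f$ from $\Sigma$ to a sphere is $\cE(f)=\frac12\int_\Sigma|\rmd f|^2\mu$. The map is harmonic if $\Delta f+|\rmd f|^2f=0$. Given $f$, we set, for vector-valued functions on a domain $U$,
 $$Q_U(u,v)=\int_U\left(\langle\rmd u,\rmd v\rangle-|\rmd f|^2\langle u,v\rangle\right)\mu,$$
 and we write $Q_U(v)=Q_U(v,v)$ and $Q=Q_\Sigma$. If $f$ is harmonic and $\langle v,f\rangle=0$, then $Q(v)$ is the second variation of $\cE$ in the direction $v$.
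\end{itemize}

\begin{defin}
A map $f:\Sigma\to\s^6$ is \emph{pseudoholomorphic} if $f_y=f\times f_x$. It is \emph{linearly full} if its image spans $\R^7$. It is \emph{superminimal} if $\langle\partial_z^jf,\partial_z^jf\rangle\equiv0$ for all $j\geqslant1$, where $\langle\,,\rangle$ is extended complex bilinearly.
\end{defin}

A pseudoholomorphic map is weakly conformal and harmonic. In particular its energy equals its area, and it is an immersion at the points where $\rmd f\neq0$. If it takes values in $\s^5$, then the last component of the equation says that it is Legendrian, and its cone is special Lagrangian in $\C^3$ \cite{hl}.

\subsection{The area of superminimal curves}

The following lemma is known (see \cite{bryant,madnick}). We include its short proof.

\begin{lemma} \label{binormal}
Let $f:\Sigma\to\s^6$ be a linearly full superminimal pseudoholomorphic immersion. Then $\mathbf b=[f_{\bar z}\times f_{\bar z\bar z}]$ extends to a holomorphic map $\Sigma\to\CP^6$ of degree $\Area(f)/4\pi$ whose image lies in no hyperplane.
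\end{lemma}

\begin{proof}
Let $T^{1,0}$ and $T^{0,1}$ be the eigenbundles of $J$ along $f$ for $i$ and $-i$. They are isotropic, and $\varphi$ restricts to a complex volume form on $T^{1,0}$. If $u,v\in T^{1,0}$ are orthogonal for the Hermitian product, then $u\times v\in T^{0,1}$ and $|u\times v|^2=2|u|^2|v|^2$.

We have $f\times f_z=if_z$, hence $f\times f_{zz}=if_{zz}$. Let $\lambda=|f_z|^2$, so that $f_{z\bar z}=-\lambda f$. The section $B=f_{zz}-(\log\lambda)_zf_z$ of $T^{1,0}$ is the $(2,0)$-part of the second fundamental form, and its zeroes are isolated by the Codazzi equation. Let $\xi=f_z\times f_{zz}=f_z\times B$. Then
\begin{equation} \label{xi}
|\xi|^2=2\lambda|B|^2,\qquad\xi_{\bar z}=-i\lambda B,\qquad B_{\bar z}=-\lambda^{-1}|B|^2f_z.
\end{equation}
Differentiating $f\times f_{zz}=if_{zz}$ gives $f_{zzz}=Y+\frac1{2i}\xi$ with $Y\in T^{1,0}$. Thus $0=\langle f_{zzz},f_{zzz}\rangle=-i\varphi(f_z,B,Y)$, and $Y$ is a combination of $f_z$ and $B$ where $B\neq0$. Since $f_z\times\xi=0$ by \eqref{cross}, we get $\xi_z=f_z\times Y\in\C\xi$. So $\mathbf b=[\bar\xi]$ is holomorphic where $B\neq0$.

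By \eqref{xi}, the Fubini-Study form that has integral $1$ on lines pulls back under $\mathbf b$ to
$$\frac1\pi\frac{\lambda^2|B|^2}{|\xi|^2}\,\rmd x\wedge\rmd y=\frac1{4\pi}\,2\lambda\,\rmd x\wedge\rmd y.$$
This is bounded, so $\mathbf b$ extends, and the formula for the degree follows. Finally, if $\langle\xi,a\rangle\equiv0$ with $a\in\C^7$, then differentiating three times with respect to $\bar z$ shows successively that $\langle B,a\rangle$, $\langle f_z,a\rangle$ and $\langle f,a\rangle$ vanish. Hence $a=0$.
\end{proof}

\section{Stable equivariant harmonic maps} \label{sec:stable}

\subsection{Minimizers}

\begin{lemma} \label{minimizer}
Let a finite group act isometrically on $\Sigma$ and orthogonally on $\R^{N+1}$. If there exist equivariant maps in $W^{1,2}(\Sigma,\s^N)$, then $\cE$ attains its minimum among them. Every minimizer is a real analytic harmonic map.
\end{lemma}

\begin{proof}
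Existence follows from the direct method. A minimizer $f$ satisfies $Q(f,v)=0$ for all bounded equivariant $v\in W^{1,2}(\Sigma,\R^{N+1})$, and hence for all bounded $v\in W^{1,2}$ by averaging over the group. So $f$ is weakly harmonic. It is smooth by H\'elein's theorem \cite{helein}, and then analytic by elliptic regularity.
\end{proof}

\subsection{A criterion for pseudoholomorphicity}

Let $G$ be a finite group of holomorphic automorphisms of $\Sigma$, let $\rho:G\to\Gtwo$ be a homomorphism, and let $f:\Sigma\to\s^6$ be a smooth equivariant map.

\begin{defin}
Let $p\in\Sigma$ have a stabilizer of order $N$, and let $\gamma_p$ be its generator that acts on $T_p\Sigma$ by $e^{2\pi i/N}$. Write the eigenvalues of $\rho(\gamma_p)$ on $(T_{f(p)}\s^6,J)$ as $e^{2\pi ia_j}$, with $a_1,a_2,a_3\in[0,1)$. The \emph{age} of $f$ at $p$ is $a_1+a_2+a_3$. It depends only on the orbit of $p$. The \emph{total age} of $f$ is the sum of the ages over all orbits.
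\end{defin}

\begin{rem} \label{ages}
The determinant is $1$, so the age is $0$, $1$ or $2$.
\begin{enumerate}
 \item If $\rho(\gamma_p)$ fixes a plane of $\R^7$ pointwise, then some $a_j$ vanishes, and the age is at most $1$.
 \item Replacing $f(p)$ by $-f(p)$ replaces $J$ by $-J$. The two ages add up to at most $3$, so one of them is at most $1$.
\end{enumerate}
\end{rem}

Let $E=f^*T\s^6$ with its complex structure $J$ and its Levi-Civita connection $\nabla$. Let $j$ be the complex structure of $\Sigma$. The operator
$$\cD v=\nabla v+J\nabla v\circ j$$
maps sections of $E$ to antilinear $E$-valued $1$-forms. It is only real linear, since $J$ is not parallel. We always restrict it to equivariant sections and forms.

\begin{lemma} \label{index}
If $\Sigma/G$ has genus $0$ and $f$ has total age $A$, then $\cD$ has real index $2(3-A)$.
\end{lemma}

\begin{proof}
The connection $\nabla-\frac12J\nabla J$ is complex linear and $G$-invariant, so it defines an invariant holomorphic structure on $E$. The operator $\cD$ differs from $2\bar\partial_E$ by a term of order zero. Its index is therefore $2\chi(F)$, where $F$ is the sheaf on $\Sigma/G\simeq\CP^1$ of equivariant holomorphic sections of $E$.

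Near a point $p$ with stabilizer of order $N$, choose a coordinate with $\gamma_p(z)=e^{2\pi i/N}z$ and a holomorphic frame $(e_1,e_2,e_3)$ that diagonalizes $\gamma_p$. The equivariant sections are the sums $\sum_jz^{Na_j}h_j(z^N)e_j$ with $h_j$ holomorphic. Thus $F$ is a vector bundle of rank $3$, and $|G|\deg F=\deg E-|G|A$. We have $\deg E=0$ because $H^2(\s^6,\Z)=0$. The Riemann-Roch formula gives $\chi(F)=3-A$.
\end{proof}

\begin{thm} \label{criterion}
Assume that $\Sigma/G$ has genus $0$. Let $f:\Sigma\to\s^6$ be an equivariant harmonic map of total age at most $3$, such that $Q(v)\geqslant0$ for every equivariant section $v$ of $f^*T\s^6$. Then $f$ is pseudoholomorphic.
\end{thm}

\begin{proof}
Let $\eta=\rmd f+J\rmd f\circ j$, that is,
$$\eta(\partial_x)=f_x+f\times f_y,\qquad\eta(\partial_y)=f_y-f\times f_x=-J\eta(\partial_x).$$
We assume that $\eta\not\equiv0$ and seek a contradiction.

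As an $\R^7$-valued form, $\eta$ is closed, because
$$\rmd\eta=-f\times(f_{xx}+f_{yy})\,\rmd x\wedge\rmd y=0.$$
So, for every section $v$ of $E$, Stokes' formula gives
$$0=\int_\Sigma\langle\rmd v\wedge\eta\rangle=-\int_\Sigma\langle\nabla_xv+J\nabla_yv,J\eta(\partial_x)\rangle\,\rmd x\wedge\rmd y.$$
The non-zero equivariant antilinear form $J\eta$ is thus orthogonal to the range of $\cD$. By Lemma \ref{index} the index of $\cD$ is non-negative. Consequently there is a smooth equivariant section $v\not\equiv0$ with $\cD v=0$, that is, $\nabla_yv=J\nabla_xv$.

We set $v'=f\times v$ and
$$a=\langle v,f_x\rangle,\quad b=\langle v,f_y\rangle,\quad a'=\langle v',f_x\rangle,\quad b'=\langle v',f_y\rangle.$$
Since $v_x=\nabla_xv-af$ and $v_y=\nabla_yv-bf$, we find
$$v_x+v'_y=f_y\times v-af,\qquad v_y-v'_x=-f_x\times v-bf.$$
Using \eqref{cross}, together with $\langle f_x\times v,f\rangle=-a'$ and $\langle f_y\times v,f\rangle=-b'$, we get
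$$|v_x+v'_y|^2+|v_y-v'_x|^2=(|f_x|^2+|f_y|^2)|v|^2+2(ab'-a'b).$$
The left-hand side has the same integral as $|v_x|^2+|v_y|^2+|v'_x|^2+|v'_y|^2$, because $\langle\rmd v\wedge\rmd v'\rangle$ is exact. As $|v'|=|v|$, it follows that
\begin{equation} \label{key}
Q(v)+Q(v')=-\int_\Sigma\left((|f_x|^2+|f_y|^2)|v|^2-2(ab'-a'b)\right)\rmd x\wedge\rmd y.
\end{equation}

The vectors $v$ and $v'$ are orthogonal and have the same length. Hence $|f_x|^2|v|^2\geqslant a^2+a'^2$ and $|f_y|^2|v|^2\geqslant b^2+b'^2$, and the integrand in \eqref{key} is at least $(a-b')^2+(a'+b)^2$. The left-hand side of \eqref{key} is non-negative by hypothesis, so the integrand vanishes identically. At a point where $v\neq0$, the vectors $f_x$ and $f_y$ therefore lie in the span of $v$ and $v'$, with $b'=a$ and $b=-a'$. This means that $f_y=Jf_x$. So $\eta$ vanishes on a non-empty open set, and everywhere by analyticity. This is a contradiction.
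\end{proof}

\begin{cor} \label{triangle}
Assume that $\Sigma\to\Sigma/G\simeq\CP^1$ has three branch values and that $\rho(G)$ fixes no non-zero vector. Assume also that, for two of the branch values, $\rho(\gamma_p)$ fixes a plane pointwise. Then there exists a non-constant equivariant pseudoholomorphic map $\Sigma\to\s^6$.
\end{cor}

\begin{proof}
Each $\rho(\gamma_p)\in\mathrm{SO}(7)$ fixes a unit vector. We can thus define an equivariant map near the three exceptional orbits, and it extends to $\Sigma$ because $\s^6$ is simply connected. Let $f$ be a minimizer given by Lemma \ref{minimizer}; it is not constant. By Remark \ref{ages}, one of the minimizers $f$ and $-f$ has total age at most $3$, and Theorem \ref{criterion} applies to it.
\end{proof}

\section{Reflection groups} \label{sec:reflection}

\subsection{Even and odd maps} \label{sec:even}

Let $T\subset\h^2$ be a compact triangle whose angles are submultiples of $\pi$. Let $s_1,s_2,s_3$ be the reflections in its sides and $\Gamma$ the group they generate. Let $\rho:\Gamma\to\mathrm O(7)$ be a homomorphism with finite image, such that $\rho(s_i)^*\varphi=-\varphi$ and $\rho(s_is_j)$ has the same order as $s_is_j$ for all $i,j$.

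Then $\ker\rho$ preserves the orientation and is torsion-free, so $\Sigma=\h^2/\ker\rho$ is a compact Riemann surface on which $\rho(\Gamma)$ acts. The subgroup $G=\rho(\Gamma)\cap\Gtwo$ acts holomorphically. The quotient $\Sigma/G$ is a sphere, with three branch values at the vertices of $T$. We identify maps on $\Sigma$ with their lifts to $\h^2$.

We call $v:\Sigma\to\R^7$ \emph{even} if $v\circ s_i=\rho(s_i)v$ for all $i$, and \emph{odd} if $v\circ s_i=-\rho(s_i)v$ for all $i$. An even map of class $W^{1,2}$ is the same as a $W^{1,2}$ map on $T$ whose trace on each side is fixed by the corresponding $\rho(s_i)$. Every $G$-equivariant map is the sum of an even map and an odd map. If $f$ is even, these two parts are orthogonal for $Q$.

In the rest of this section, $f$ is a harmonic map from $\Sigma$ to a sphere. A \emph{solution} is a function $u$ on $\h^2$ such that $\Delta u+|\rmd f|^2u=0$. The coordinates of $f$ are solutions. A solution is superharmonic where it is non-negative, so the strong maximum principle and Hopf's boundary lemma apply to it there.

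\subsection{Functions with values in a sector}

Let $U\subset\h^2$ be a compact convex polygon and let $\alpha\in(0,\pi/2)$. We declare each side of $U$ to be of type $0$, of type $\alpha$, Dirichlet, or free. Let $\cV$ be the space of functions $u\in W^{1,2}(U,\C)$ whose trace lies in $e^{i\beta}\R$ on the sides of type $\beta\in\{0,\alpha\}$ and vanishes on the Dirichlet sides. A solution in $\cV$ is called \emph{natural} if its normal derivative lies in $ie^{i\beta}\R$ on the sides of type $\beta$ and vanishes on the free sides.

Let $C_\alpha=\{re^{i\theta}\mid r\geqslant0,\ 0\leqslant\theta\leqslant\alpha\}$. The \emph{folding map}
$$\Pi_\alpha:\C\to C_\alpha,\qquad re^{i\theta}\mapsto r\exp\left(i\min(\dist(\theta,\pi\Z),\alpha)\right),$$
is $1$-Lipschitz, preserves the modulus, and sends each of the lines $\R$ and $e^{i\alpha}\R$ into itself. So it acts on $\cV$ without increasing $|\rmd u|$. The next lemma is a version of the classical positivity argument for ground states.

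\begin{lemma} \label{sector}
Let $u\in\cV$ be a natural solution such that $u\not\equiv0$ and $u(U)\subset C_\alpha$.
\begin{enumerate}
 \item We have $Q_U\geqslant0$ on $\cV$.
 \item Assume that both types $0$ and $\alpha$ occur. Then $u$ maps the interior of $U$ and the open free sides into the interior of $C_\alpha$. On the open sides of type $0$ or $\alpha$, neither $u$ nor the normal derivative of $\arg u$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
The solutions $\re u$ and $\re(e^{-i\alpha}u)$ are non-negative and not identically zero, so they are positive in the interior of $U$.
\begin{enumerate}
 \item Let $\lambda$ be the lowest eigenvalue of $Q_U$ on $\cV$ with respect to the $L^2$ norm. Folding an eigenfunction gives an eigenfunction $u_1$ with values in $C_\alpha$. By Green's formula, $0=Q_U(u,u_1)=\lambda\int_U\langle u,u_1\rangle\mu$. Since $\langle u,u_1\rangle\geqslant|u||u_1|\cos\alpha$, we get $\lambda=0$.
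 \item On a side of type $\beta$, the normal derivative of $\re(e^{-i\beta}u)$ vanishes, so $u\neq0$ on the open side by Hopf's lemma. The non-negative solution $\im u$ is then positive on the open sides of type $\alpha$, hence in the interior of $U$. By Hopf's lemma again, it is positive on the open free sides and has non-zero normal derivative on the open sides of type $0$. The same argument applies to $\im(e^{i\alpha}\bar u)$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Nodal sets}

Injectivity will be proved with the following variant of Rad\'o's lemma.

\begin{lemma} \label{rado}
Let $U\subset\h^2$ be a compact convex polygon, and assume that some solution is positive in its interior $\mathring U$. Let $u$ be a real solution that has exactly two zeroes on $\partial U$ and changes sign along $\partial U$ at these points. Then $\rmd u\neq0$ on $\{u=0\}\cap\mathring U$, and this set is connected.
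\end{lemma}

\begin{proof}
The existence of a positive solution implies that $Q_U\geqslant0$ on $W^{1,2}_0(U)$. Let $N$ be a component of $\{u\neq0\}\cap\mathring U$, and suppose that $u=0$ on $\partial N$. Then $u\mathbf 1_N\in W^{1,2}_0(U)$ and $Q_U(u\mathbf 1_N)=0$, so $u\mathbf 1_N$ satisfies the equation in $\mathring U$. It vanishes on an open set, which contradicts analyticity. Therefore $\partial N$ meets one of the two open arcs of $\partial U$ on which $u\neq0$. It follows that $\{u>0\}\cap\mathring U$ and $\{u<0\}\cap\mathring U$ are connected.

At an interior zero where $\rmd u=0$, the leading term of $u$ is a harmonic polynomial of degree at least $2$. So $u$ takes the signs $+,-,+,-$ on four successive short rays. Joining the two positive rays in $\{u>0\}$ gives a Jordan curve that separates the two negative rays, which is impossible. The zero set is thus a closed one-dimensional submanifold of $\mathring U$. Each of its components separates $\mathring U$, and its complement has only two components, so it is connected.
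\end{proof}

\section{Compact pseudoholomorphic curves} \label{sec:compact}

\subsection{Curves with torsion}

We fix an integer $g\geqslant3$ and we set
$$n=4g,\qquad m=2g-2,\qquad\zeta=e^{2\pi i/n},\qquad\alpha=\frac{\pi m}n\in\left(0,\frac\pi2\right).$$
Thus $\zeta^m=-\zeta^{-2}=e^{2i\alpha}$. Let $T$ be the triangle with vertices $P$, $M$, $R$ and respective angles $\pi/n$, $\pi/2$, $\pi/4$. Let $s_1$, $s_2$, $s_3$ be the reflections in $[PM]$, $[PR]$, $[MR]$. We orient $\h^2$ so that $\tau=s_2s_1$ is the rotation of angle $2\pi/n$ about $P$. We define
\begin{align*}
\rho(s_1)w&=(\bar w_1,\bar w_2,\bar w_3,w_0),\\
\rho(s_2)w&=(\zeta\bar w_1,-\zeta\bar w_2,\zeta^m\bar w_3,w_0),\\
\rho(s_3)w&=(w_2,w_1,w_3,-w_0).
\end{align*}
These involutions change $\varphi$ into $-\varphi$. The element
$$\rho(\tau)=\diag(\zeta,-\zeta,\zeta^m,1)$$
has order $n$. The element $\rho(s_1s_3)$ is an involution that conjugates $\rho(\tau)$ to $\rho(\tau)^{2g-1}$, and $\rho(s_2s_3)^2=\rho(\tau)^{2g}=\diag(-1,-1,1,1)$. So we are in the setting of Section \ref{sec:even}, with $|G|=8g$.

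By the Riemann-Hurwitz formula, $\Sigma$ has genus $g$. The central involution $\rho(\tau)^{2g}$ fixes the two points of the orbit of $P$ and the $2g$ points of the orbit of $R$. Moreover $\tau$ fixes the former and permutes the latter cyclically. Hence $\Sigma$ is the hyperelliptic curve $Y^2=X(X^{2g}-1)$.

The $2n$ images of $T$ around $P$ form a regular right-angled $n$-gon $D\subset\h^2$, and $\Sigma$ is the union of the images of $D$ and $s_3D$. Let $z$ be the Riemann map from $D$ to the closed unit disc that sends $P$ to $0$ and $M$ to $1$. Then $T=\{0\leqslant\arg z\leqslant\pi/n\}$. We set $S=T\cup s_2T$, and we introduce three spaces as in Section \ref{sec:reflection}.
\begin{itemize}
 \item $\cV_0$ on $T$: the side $[MR]$ is Dirichlet and the two others are free.
 \item $\cV_3$ on $T$: the side $[PM]$ is of type $0$, $[PR]$ is of type $\alpha$, and $[MR]$ is free.
 \item $\cV_{12}$ on $S$, with the angle $2\pi/n$ in place of $\alpha$: the side $[PM]$ is of type $0$, $s_2[PM]$ is of type $2\pi/n$, $[MR]$ is free, and $s_2[MR]$ is Dirichlet.
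\end{itemize}
If $v$ is even and $\psi=v_1+v_2$, then $\psi\circ s_2=\zeta(\bar v_1-\bar v_2)$. It follows that $v\mapsto(\psi,v_3,v_0)$ is a bijection from the even $W^{1,2}$ maps onto the triples in $\cV_{12}\times\cV_3\times\cV_0$ whose last entry is real. We have
\begin{equation} \label{psi}
|\psi|^2+|\psi\circ s_2|^2=2(|v_1|^2+|v_2|^2),
\end{equation}
and the same identity holds for the differentials.

We first need an estimate for the energy.

\begin{lemma} \label{energy}
There exists an even map $\Sigma\to\s^6$ of energy less than $4\pi m$.
\end{lemma}

\begin{proof}
Let $h$ be the even map given on $D$ by
$$h=\left(0,0,\frac{2z^m}{1+|z|^{2m}},\frac{1-|z|^{2m}}{1+|z|^{2m}}\right).$$
It has energy $4\pi m$. Writing $z=e^{t+i\theta}$, we have $|\rmd h|^2\mu=2m^2\cosh^{-2}(mt)\,\rmd t\,\rmd\theta$. In this proof $Q$ is the form associated with $h$.

We expand $\max(\cos x,0)=\sum_{l\in\Z}b_le^{ilx}$. The non-zero coefficients are
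$$b_0=\frac1\pi,\qquad b_{\pm1}=\frac14,\qquad b_{\pm2j}=\frac{(-1)^{j+1}}{\pi(4j^2-1)}\quad(j\geqslant1),$$
so that $\sum_{l\geqslant1}lb_l^2=\frac1{16}+\frac1{4\pi^2}$. Let
$$\psi=b_0e^{t+i\theta}\left(1-m\tanh(mt)\right)+\sum_{l\neq0}b_le^{|1+2gl|t}e^{i(1+2gl)\theta}.$$
This function is bounded and has finite energy. Its boundary values are $e^{i\theta}\max(\cos2g\theta,0)$, and its restriction to $S$ belongs to $\cV_{12}$.

The terms of this series are orthogonal for $Q_D$. The function $u(t)=e^t(1-m\tanh(mt))$ satisfies $u''=(1-2m^2\cosh^{-2}(mt))u$, with $u(0)=1$ and $u'(0)=1-m^2$. So the first term contributes $2\pi b_0^2(1-m^2)$ to $Q_D(\psi)$. We bound the contribution of each of the other terms by its Dirichlet integral $2\pi|1+2gl|b_l^2$. This gives
$$\frac{Q_D(\psi)}{2\pi}\leqslant\frac{1-m^2}{\pi^2}+4g\left(\frac1{16}+\frac1{4\pi^2}\right)<\frac{1-m^2+4g}{\pi^2}<0,$$
since $g\geqslant3$. By symmetry $Q_D(\psi)=nQ_S(\psi)$. The even map $v$ that corresponds to $(\psi,0,0)$ therefore satisfies $Q(v)<0$, and $(h+\varepsilon v)/|h+\varepsilon v|$ has smaller energy than $h$ for small $\varepsilon>0$.
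\end{proof}

Let now $f$ minimize the energy among even maps into $\s^6$, and let $\psi=f_1+f_2$. By \eqref{psi}, folding $\psi$ and $f_3$ and replacing $f_0$ by $|f_0|$ on $T$ gives another minimizer. So we assume from now on that
$$\psi(S)\subset C_{2\pi/n},\qquad f_3(T)\subset C_\alpha,\qquad f_0\geqslant0\textrm{ on }T.$$
By Lemma \ref{minimizer}, $f$ is an analytic harmonic map. By symmetry, $\psi$, $f_3$ and $f_0$ are natural solutions in $\cV_{12}$, $\cV_3$ and $\cV_0$. The fixed spaces of $\rho(\tau)$ and $\rho(s_2s_3)$ are lines, which forces
\begin{equation} \label{vertices}
f(P)=(0,0,0,1),\qquad f(R)=(0,0,e^{i\alpha},0).
\end{equation}

\begin{lemma} \label{stable}
The map $f$ is linearly full, and $Q(v)\geqslant0$ for every $G$-equivariant map $v:\Sigma\to\R^7$.
\end{lemma}

\begin{proof}
Suppose that $\psi\equiv0$. Then $f$ maps $D$ into a closed hemisphere of $\s^2$, and $\partial D$ into its equator. Since $f_3\circ\tau=\zeta^mf_3$, the degree of the boundary map is congruent to $m$ modulo $n$, so its absolute value is at least $m$. Thus $\cE(f)\geqslant4\pi m$, contrary to Lemma \ref{energy}.

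So $\psi\not\equiv0$. Since $f_2=f_1\circ s_3$, and by \eqref{vertices}, none of $f_1$, $f_2$, $f_3$, $f_0$ vanishes identically. The four summands of $\C\oplus\C\oplus\C\oplus\R$ are irreducible and pairwise non-isomorphic real representations of the group generated by $\rho(\tau)$. The span of the image of $f$ is invariant under this group, hence it is $\R^7$.

By Lemma \ref{sector}, the form is non-negative on $\cV_{12}$, $\cV_3$ and $\cV_0$, so $Q\geqslant0$ on even maps. Let $v$ be odd. The map $(w_1,w_2)\mapsto(iw_1,-iw_2)$ anticommutes with the action of each $\rho(s_i)$ on $\C^2$, so $(iv_1,-iv_2,0,0)$ is even. Next, $iv_3$ belongs to $\cV_3$. Finally, $v_0$ vanishes on $[PM]$ and $[PR]$, so it also belongs to $\cV_3$. Hence $Q(v)\geqslant0$.
\end{proof}

\begin{lemma} \label{injective}
The differential of $f$ does not vanish. If $p\neq p'$ in $\Sigma$ and $f(p)=f(p')$, then $p$ and $p'$ lie in the orbit of $R$.
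\end{lemma}

\begin{proof}
The functions $\re\psi$ and $\re f_3$ are invariant under $s_1$ and $s_3$. So they are non-negative near $M$, hence positive at $M$. With Lemma \ref{sector} and \eqref{vertices}, this shows that $f_3\neq0$ on $T\setminus\{P\}$ and $\psi\neq0$ on $T\setminus\{P,R\}$. Also, $f_0$ is positive in $\mathring D$ and vanishes on $\partial D$.

\emph{Step 1: the argument of $f_3$.} Let $\theta=\arg f_3$. For $\beta\in(0,\alpha)$, we apply Lemma \ref{rado} to $\im(e^{-i\beta}f_3)$ on the triangle $T\cup s_3T$. The two boundary zeroes are $P$ and $s_3P$, and $\re f_3$ is positive in the interior. So $\theta$ has no critical point in the interior of this triangle, and its level sets there are connected. By Hopf's lemma, $\rmd\theta\neq0$ on the open sides too. Hence $\rmd\theta\neq0$ on $T\setminus\{P,R\}$.

Since $\theta\circ s_3=\theta$, the function $\theta$ is strictly increasing from $0$ to $\alpha$ along $[MR]$. Each level curve thus crosses $[MR]$ once, and the level sets of $\theta$ in $T\setminus([MR]\cup\{P\})$ are connected. We continue $\theta$ by reflection to the universal cover of $D\setminus\{P\}$. It equals $j\alpha$ on the ray $\arg z=j\pi/n$, it takes intermediate values between consecutive rays, and it is strictly increasing along $\partial D$.

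\emph{Step 2: $(f_3,f_0)$ is injective on $T$.} We claim that $\xi=f_3/f_0$ has an invertible differential on $\mathring D\setminus\{P\}$. Otherwise, there exist a point $p$ and $\beta\in\R$ such that $\re(e^{-i\beta}\xi)$ is critical at $p$, with a value $c\geqslant0$. As $\rmd\theta(p)\neq0$, we have $c>0$, and we may assume that $|\theta(p)-\beta|<\pi/2$.

Let $j_-$ be the largest integer with $j_-\alpha\leqslant\beta-\pi/2$, and $j_+$ the smallest integer with $j_+\alpha\geqslant\beta+\pi/2$. Then $\pi/2\leqslant|j_\pm\alpha-\beta|<\pi$. The sector $U=\{j_-\pi/n\leqslant\arg z\leqslant j_+\pi/n\}$ of $D$ has an angle less than $2\pi/m$ at $P$, and $p\in\mathring U$. The solution
$$u=\re(e^{-i\beta}f_3)-cf_0$$
is negative on $\partial U\cap\mathring D$ and equals $|f_3|\cos(\theta-\beta)$ on $U\cap\partial D$. It thus has exactly two zeroes on $\partial U$, where it changes sign. But $u(p)=0$ and $\rmd u(p)=0$, while $f_0>0$ in $\mathring U$. This contradicts Lemma \ref{rado} and proves the claim.

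Consequently, $|\xi|$ is strictly monotone along each level curve of $\theta$ in $T\setminus([MR]\cup\{P\})$, and $\xi$ is injective on $T\setminus[MR]$. On $[MR]$, where $f_0=0$, the function $\theta$ is injective. So $(f_3,f_0)$ is injective on $T$.

\emph{Step 3: the function $f_1$.} We have $2f_1=\psi+\zeta\,\overline{\psi\circ s_2}$, and both terms map $S$ into $C_{2\pi/n}$. By Lemma \ref{sector} and the symmetry $f_1\circ s_2=\zeta\bar f_1$, the function $f_1$ does not vanish on $S\setminus\{P,R\}$, and there it takes values in $\partial C_{2\pi/n}$ only on $[PM]$ and $s_2[PM]$. Since $f_1\circ\tau=\zeta f_1$, the zeroes of $f_1$ in $D$ are $P$ and the vertices of $D$. For every other point $p\in D$,
\begin{equation} \label{chamber}
p\in\tau^jS\quad\Longleftrightarrow\quad f_1(p)\in\zeta^jC_{2\pi/n}.
\end{equation}

\emph{Step 4: conclusion.} By Step 1, it remains to check that $\rmd f\neq0$ at $P$ and $R$. This follows from Hopf's lemma. Indeed, $\im f_1$ is positive on the half disc $\{0<\arg z<\pi\}$ and vanishes at $P$. Likewise, $\re\psi$ is positive in the interior of $S\cup s_3S$, which is a half disc near $R$, and vanishes at $R$.

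Let now $f(p)=f(p')$. The image of $D$ in $\Sigma$ is $\{f_0\geqslant0\}$, so after applying $s_3$ if necessary we may lift $p$ and $p'$ to $D$. If $f_1(p)=0$, then either both points are $P$, or both are vertices of $D$. If $f_1(p)\neq0$, then by \eqref{chamber} we may assume that $p,p'\in S$. We have $\theta<\alpha$ on $T\setminus[PR]$ and $\alpha<\theta\leqslant2\alpha<\pi$ on $s_2T\setminus[PR]$. So both points lie in $T$ or both lie in $s_2T$, and $p=p'$ by Step 2.
\end{proof}

\begin{thm} \label{wiman}
Let $g\geqslant3$ be an integer, and let $\Sigma$ be the compact Riemann surface of genus $g$ defined by $Y^2=X(X^{2g}-1)$. There exists a pseudoholomorphic immersion $\Sigma\to\s^6$ with the following properties.
\begin{enumerate}
 \item It is linearly full, and its area is less than $8\pi(g-1)$.
 \item It is not superminimal.
 \item If $g$ is even, it is an embedding. If $g$ is odd, it identifies exactly $g$ pairs of points.
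\end{enumerate}
\end{thm}

\begin{proof}
The maps $(f_1,f_2,\pm f_3,\pm f_0)$ are even and harmonic, and they have the same form $Q$ as $f$. By \eqref{vertices}, the two signs change the values at $R$ and at $P$ into their opposites independently. The involution $\rho(s_1s_3)$, which corresponds to $M$, fixes a $3$-dimensional subspace. By Remark \ref{ages}, one of these four maps has total age at most $3$; we call it $\tilde f$. It is pseudoholomorphic by Lemma \ref{stable} and Theorem \ref{criterion}, and it is an immersion by Lemma \ref{injective}.
\begin{enumerate}
 \item This follows from Lemmas \ref{stable} and \ref{energy}, since $4\pi m=8\pi(g-1)$.
 \item Suppose that $\tilde f$ is superminimal. The map $\mathbf b$ of Lemma \ref{binormal} is $G$-equivariant and has degree less than $m$. We extend $w_3$ and $w_0$ to complex linear forms on $\C^7$. Then $u=w_3(\mathbf b)/w_0(\mathbf b)$ is a non-zero meromorphic function on $\Sigma$ of degree less than $m$, and $u\circ\tau=\zeta^mu$. Its order at $P$ is therefore congruent to $m$ modulo $n=2m+4$. So $u$ has a zero or a pole of order at least $m$ at $P$, which is a contradiction.
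 \item By Lemma \ref{injective}, only the $2g$ points $\tau^jR$ of $\Sigma$ can be identified. We have $f(\tau^jR)=(0,0,\zeta^{jm}e^{i\alpha},0)$. The order of $\zeta^m=e^{2\pi i(g-1)/2g}$ is $2g$ if $g$ is even, and $g$ if $g$ is odd. \qedhere
\end{enumerate}
\end{proof}

\begin{rem} \label{genus2}
For $g=2$, the map $h$ of Lemma \ref{energy} is the hyperelliptic projection of the Bolza surface. Nayatani and Shoda \cite{ns} proved that the first non-zero eigenvalue of the metric that it induces is $2$. As $G$ fixes no non-zero vector, this implies that $h$ minimizes the energy among equivariant maps. So Lemma \ref{energy} fails in genus $2$.
\end{rem}

\subsection{Special Legendrian Fermat curves}

We fix an integer $k\geqslant4$ and we now set $\alpha=\pi/k$. In this section we replace $\Omega$ by $e^{-i\alpha}\Omega$ in the definition of $\varphi$, which amounts to a unitary change of coordinates in $\C^3$.

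Let $T'\subset\h^2$ be the equilateral triangle with angles $\alpha$. We denote its vertices by $A_1,A_2,A_3$ and the side opposite to $A_j$ by $\ell_j$. The medians cut $T'$ into six triangles with angles $\pi/2$, $\pi/3$, $\pi/2k$. Let $T$ be one of them with a side contained in $\ell_3$. The group $\Gamma$ is generated by the reflections in the $\ell_j$ and by the symmetries of $T'$, and we define $\rho$ as follows.
\begin{itemize}
 \item The reflection in $\ell_j$ is sent to the map $\sigma_j$ that changes $w_j$ into $e^{2i\alpha}\bar w_j$, conjugates the two other complex coordinates, and fixes $w_0$.
 \item A permutation of the vertices acts by the same permutation of $w_1,w_2,w_3$, and it multiplies $w_0$ by its signature.
\end{itemize}
We have $\sigma_2\sigma_3=\diag(1,e^{2i\alpha},e^{-2i\alpha},1)$, and the hypotheses of Section \ref{sec:even} hold. The group $H$ generated by the $\sigma_j$ contains with index $2$ the group $H_0\simeq(\Z/k\Z)^2$ of diagonal matrices of $\mathrm{SU}(3)$ whose entries are $k$-th roots of unity. The surface $\Sigma$ is an $H_0$-covering of the double of $T'$, branched with order $k$ over the three vertices. Hence it is the Fermat curve $X^k+Y^k+Z^k=0$.

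\begin{thm} \label{fermat}
For every integer $k\geqslant4$, the Fermat curve of degree $k$ admits a conformal special Legendrian embedding into $\s^5$.
\end{thm}

\begin{proof}
\emph{Step 1: existence.} For $j\in\{1,2,3\}$, let $\cV'_j$ be the space on $T'$ for which $\ell_j$ is of type $\alpha$ and the two other sides are of type $0$. An even map into $\s^5$ is a map on $T'$ that commutes with the permutations and whose $j$-th component lies in $\cV'_j$. Such maps exist: the moduli of the components can be taken from a symmetric partition of unity, with the $j$-th one vanishing near the ends of $\ell_j$.

Let $f$ be a minimizer among these maps. After folding, we may assume that $f_j(T')\subset C_\alpha$ for each $j$. The $f_j$ are natural solutions, and none of them is zero since they are permuted by the symmetries. By Lemma \ref{sector}, $Q_{T'}\geqslant0$ on each $\cV'_j$.

We check that $Q(v)\geqslant0$ for every $G$-equivariant map $v:\Sigma\to\R^7$. If $v$ is odd, then $iv_j\in\cV'_j$; moreover $v_0$ vanishes on $\partial T'$, so $v_0\in\cV'_1$. If $v$ is even, then $v_j\in\cV'_j$; moreover $v_0$ vanishes on the medians, so $v_0\mathbf 1_T\in\cV'_1$. In both cases $Q(v)\geqslant0$.

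The rotations of orders $2$ and $3$ at the vertices of $T$ act on $\R^7$ with $3$-dimensional fixed spaces. By Remark \ref{ages} and Theorem \ref{criterion}, one of the maps $f$ and $-f$ is pseudoholomorphic. It takes values in $\s^5$, so it is weakly conformal and special Legendrian. It remains to prove that $f$ is an embedding.

\emph{Step 2: the boundary.} The point $f(A_j)$ is the $j$-th basis vector of $\C^3$. Away from the vertices, Lemma \ref{sector} shows that the functions $\theta_j=\arg f_j$ are defined. They take values in $(0,\alpha)$ in the interior of $T'$. On the open side $\ell_j$ we have $\theta_j=\alpha$, and the two other arguments vanish. In particular, the interior, the three open sides and the three vertices have disjoint images.

Let $\partial_t$ and $\partial_\nu$ be the unit tangential and normal derivatives along $\ell_3$. The third component of the equation $\partial_\nu f=\pm f\times\partial_tf$ gives
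$$|f_1\partial_tf_2-f_2\partial_tf_1|=|\partial_\nu f_3|.$$
On the open side $\ell_3$, the right-hand side is positive by Lemma \ref{sector}, and $f_1$ and $f_2$ are real and positive. So $f_2/f_1$ is strictly monotone along $\ell_3$, from $0$ at $A_1$ to $+\infty$ at $A_2$. By symmetry, $f$ is injective on $\partial T'$.

\emph{Step 3: the interior.} We apply Lemma \ref{rado} to $\im(e^{-i\beta}f_j)$ with $\beta\in(0,\alpha)$, whose boundary zeroes are the ends of $\ell_j$. It shows that $\theta_j$ has no critical point in the interior of $T'$ and that its level sets are connected.

Suppose that $\rmd\theta_1\wedge\rmd\theta_2=0$ at an interior point $p$. The Legendrian condition reads $\sum_j|f_j|^2\rmd\theta_j=0$, so the three non-zero covectors $\rmd\theta_j(p)$ are proportional. Two of them are then positive multiples of each other, and by symmetry we may assume that these are the first two. Let $u_j=\im(e^{-i\theta_j(p)}f_j)$. For a suitable $c>0$, the solution $u=u_1-cu_2$ vanishes at $p$ together with its differential. It vanishes at $A_3$, it is positive on $\ell_1\setminus\{A_3\}$, and it is negative on $\ell_2\setminus\{A_3\}$. On $\ell_3$ we have
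$$u=-f_1\sin\theta_1(p)+cf_2\sin\theta_2(p),$$
which vanishes exactly once by Step 2. This contradicts Lemma \ref{rado}.

Hence $\theta_2$ is strictly monotone along each level curve of $\theta_1$, and $f$ is injective on $T'$.

\emph{Step 4: conclusion.} Away from the vertices of $T'$ we have $\rmd\theta_1\neq0$, by Step 3 and Lemma \ref{sector}. The function $f_2$ maps the $2k$ copies of $T'$ around $A_1$ into the $2k$ successive sectors of angle $\alpha$. So $\im f_2$ is positive on a half disc centered at $A_1$, and $\rmd f(A_1)\neq0$ by Hopf's lemma. Thus $f$ is an immersion.

Every point of $\Sigma$ is the image of a point of $T'$ by an element of $H$. Let $f(p)=\gamma f(p')$ with $p,p'\in T'$ and $\gamma\in H$. On each coordinate, $\gamma$ acts by an element of the dihedral group generated by the reflections in the sides of $C_\alpha$, and $C_\alpha$ meets each orbit of this group exactly once. So $f(p)=f(p')$. Then $p=p'$, and $\gamma$ fixes $f(p)$. There are three cases.
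\begin{itemize}
 \item If $p$ is an interior point, then each $f_j(p)$ lies in the interior of $C_\alpha$, so $\gamma=1$.
 \item If $p$ lies on the open side $\ell_j$, then no coordinate of $f(p)$ in $\C^3$ vanishes, so its stabilizer in $H_0$ is trivial. Hence $\gamma\in\{1,\sigma_j\}$.
 \item If $p$ is a vertex, say $A_1$, then the stabilizer of $f(p)$ in $H_0$ is generated by $\sigma_2\sigma_3$. Hence $\gamma$ lies in the group generated by $\sigma_2$ and $\sigma_3$.
\end{itemize}
In all cases $\gamma$ fixes the point $p$ of $\Sigma$. So $f$ is injective.
\end{proof}

\begin{rem}
By \cite[Section 4.1]{dz}, the induced metric is a conformal generalized Ricci metric of type $(6,0,1)$ on the Fermat curve. For large $k$, two families of special Legendrian surfaces with the symmetries of the Fermat curve are constructed in \cite{hop}. We expect that our surfaces coincide with the embedded family found there, but we have not proved this.
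\end{rem}

\end{document}
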